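\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\cH{\mathcal{H}}
\def\cE{\mathcal{E}}
\def\cX{\mathcal{X}}
\def\cC{\mathcal{C}}
\def\cP{\mathcal{P}}
\def\cA{\mathcal{A}}
\def\cN{\mathcal{N}}
\def\bL{\mathbb{L}}
\def\bH{\mathbb{H}}
\def\fa{\mathfrak{a}}
\renewcommand{\O}{\Omega}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Uniqueness and nondegeneracy for fractional Dirichlet problems in boxes and cylinders via correlation inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

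\begin{document}
\maketitle

\begin{abstract}
We prove that the exterior Dirichlet problem for $(-\Delta)^su+\lambda u=u^p$ in a Cartesian product of balls, for instance a rectangle, a box or a circular cylinder, has exactly one positive solution, and that this solution is nondegenerate. This holds for every $s\in(0,1)$, every subcritical $p\geq2$ and every $\lambda$ for which solutions exist. For subcritical $p\in(1,2)$ we show that the solutions bifurcating from the first eigenvalue form a single nondegenerate curve over the whole range of $\lambda$. The proofs replace the counting of nodal domains by the FKG inequality for a heat flow in the Caffarelli--Silvestre extension.
\end{abstract}

\section{Introduction and main results}

This paper concerns the number of solutions of the fractional Lane--Emden type problem
\begin{align}\label{main}
(-\Delta)^su+\lambda u=u^p\quad\text{in }\O,\qquad u>0\quad\text{in }\O,\qquad u=0\quad\text{in }\R^N\setminus\O .
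\end{align}
Here $\O\subset\R^N$ is a bounded domain, $N\geq2$, $s\in(0,1)$, $p>1$, and
\[
(-\Delta)^su(x):=c_{N,s}\,p.v.\int_{\R^N}\frac{u(x)-u(z)}{|x-z|^{N+2s}}\,dz
\]
is normalized to have symbol $|\xi|^{2s}$. A solution $u$ is \emph{nondegenerate} if $w=0$ is the only solution of
\begin{align}\label{lin}
(-\Delta)^sw+\lambda w=pu^{p-1}w\quad\text{in }\O,\qquad w=0\quad\text{in }\R^N\setminus\O .
\end{align}
Its \emph{Morse index} is the number of negative Dirichlet eigenvalues of $(-\Delta)^s+\lambda-pu^{p-1}$. We always take $p<\frac{N+2s}{N-2s}$. Then \eqref{main} is solvable exactly when $\lambda>-\lambda_1^s(\O)$, where $\lambda_1^s(\O)$ is the first Dirichlet eigenvalue of $(-\Delta)^s$, see \cite{SV}. Some hypothesis on $\O$ is needed for uniqueness \cite{DLS}.

Let us recall what is known. Dieb, Ianni and Salda\~na \cite{DIS} proved uniqueness and nondegeneracy in smooth domains when $p$ is close to $1$, and also when $s$ is close to $1$ if the local problem has these properties. They proposed to reach the remaining parameters by continuation, and identified the missing tools: ODE methods, nodal theorems, and Hopf lemmas for functions that change sign. In an interval the problem was then solved for $\lambda\geq0$ by Fall and Weth \cite{FW1}. In a ball of higher dimension the same authors \cite{FW2} treated the solutions of Morse index one for $\lambda\geq0$, building on the work of Frank, Lenzmann and Silvestre \cite{FLS} in $\R^N$. These proofs use the planar topology of radial extensions.

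The next natural class consists of the domains that are symmetric and convex in $N$ orthogonal directions. There, least energy solutions are unique if $\lambda>0$ and the domain is large \cite{DIS2}. For $\lambda=0$ and smooth $\O$, De Marchis, Ianni and Salda\~na \cite{DMIS} recently obtained uniqueness and nondegeneracy when $p$ is close to the critical exponent, and conjectured that no restriction on $p$ is needed. Outside the ball, all the results just quoted are perturbative.

We obtain a nonperturbative result for the domains of this class which are \emph{products of balls},
\begin{align}\label{prod}
\O=B_{R_1}^{n_1}\times\dots\times B_{R_k}^{n_k},\qquad n_1+\dots+n_k=N,
\end{align}
where $B_R^n\subset\R^n$ is the open ball of radius $R$ centred at the origin, and $k\geq1$, $n_i\geq1$, $R_i>0$ are arbitrary. Rectangles, boxes and circular cylinders of any proportions have this form.

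\begin{theorem}\label{thm:uniq}
Let $N\geq2$, $s\in(0,1)$, and let $\O$ be as in \eqref{prod}. If $2\leq p<\frac{N+2s}{N-2s}$ and $\lambda>-\lambda_1^s(\O)$, then \eqref{main} has exactly one solution. This solution is nondegenerate and has Morse index one.
\end{theorem}

Nothing is assumed about the energy or the Morse index of the solutions, and negative values of $\lambda$ are allowed.

It is useful to compare with the case $s=1$. For $\lambda=0$, uniqueness in doubly symmetric planar domains is due to Dancer \cite{Dancer}, see also \cite{DGP}, and it has just been proved in all convex planar domains \cite{CLPZZ,BCDT}. These arguments are two-dimensional, whereas the extension of a planar fractional problem has three variables. For $\lambda<0$, the square was treated with computer assistance for $p=2$ in \cite{MPPR1} and for $p=3$ in \cite{MPPR2}. As observed in \cite{DIS}, the method of that paper does not transfer these two results to $s<1$. Their fractional counterparts are contained in Theorem~\ref{thm:uniq}.

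\begin{corollary}
Let $\O\subset\R^2$ be a rectangle and $\lambda>-\lambda_1^s(\O)$. If $p=2$ and $s\in(\frac13,1)$, or $p=3$ and $s\in(\frac12,1)$, then \eqref{main} has exactly one solution, and it is nondegenerate.
\end{corollary}

The range of exponents in Theorem~\ref{thm:uniq} is nonempty only if $N<6s$. Our second result holds for all $N$, $s$ and subcritical $p$.

\begin{theorem}\label{thm:branch}
Let $N\geq2$, $s\in(0,1)$, $1<p<\frac{N+2s}{N-2s}$, and let $\O$ be as in \eqref{prod}. There is a $C^1$ curve $\lambda\mapsto u_\lambda$ of solutions of \eqref{main}, defined on $(-\lambda_1^s(\O),\infty)$, such that $u_\lambda\to0$ uniformly as $\lambda\to-\lambda_1^s(\O)$ and every $u_\lambda$ is nondegenerate with Morse index one. In particular, this branch has neither turning points nor secondary bifurcations.
\end{theorem}

For $1<p<2$ we do not exclude solutions lying off this curve, and our method does not apply to domains which are not products; see Remark~\ref{rmk:limits}.

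Let us describe the proofs. Solutions depend only on the radial variables $r_1,\dots,r_k$ of the factors, and the Caffarelli--Silvestre extension \cite{CS} adds a variable $y$. We show that the heat flow of the extended Schr\"odinger operator is totally positive in the $k+1$ variables $(r,y)$ whenever the potential is decreasing and supermodular. It follows that a second symmetric eigenfunction, divided by a suitable positive function, is monotone in each variable (Theorem~\ref{thm:second}). This is our substitute for a nodal theorem. The FKG inequality then gives the sign of the integrals which, in radial problems, are handled by counting zeros. It also gives an averaged Hopf lemma on each face of $\O$, which contradicts the Pohozaev identity at a degenerate solution of Morse index one. To exclude solutions of higher index, we compare an arbitrary solution with $u_\lambda$ and let $\lambda$ approach its parameter from both ends of the branch.

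The correlation inequalities we use are due to Fortuin, Kasteleyn and Ginibre \cite{FKG}, Holley \cite{Holley}, and Ahlswede and Daykin \cite{AD}, in the form given by Karlin and Rinott \cite{KR}. The principle that a monotone reversible Markov chain has a monotone second eigenfunction is known for spin systems, see \cite{Nacu}. Deducing nondegeneracy from a Pohozaev identity and then using continuation is a classical scheme, see \cite{DGP,FW2}.

The paper is organized as follows. Section~\ref{sec:prelim} collects notation, qualitative properties of solutions, and the correlation inequalities. Section~\ref{sec:linear} contains the linear theory. Theorem~\ref{thm:branch} is proved in Section~\ref{sec:branch} and Theorem~\ref{thm:uniq} in Section~\ref{sec:uniq}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Functional setting and notation}

From now on $\O$ is as in \eqref{prod} and $1<p<\frac{N+2s}{N-2s}$. We write $x=(x^1,\dots,x^k)$ with $x^i\in\R^{n_i}$, and set $r_i:=|x^i|$ and $\delta(x):=\operatorname{dist}(x,\partial\O)$. The \emph{faces}
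\[
\Gamma_i:=\{r_i=R_i,\ r_j<R_j\text{ for }j\neq i\}
\]
are smooth and cover $\partial\O$ up to a set of zero surface measure. Let $\cH_0^s(\O)$ be the space of functions in $H^s(\R^N)$ that vanish outside $\O$, let $K(z):=c_{N,s}|z|^{-N-2s}$, and let
\[
\cE(u,v):=\frac12\iint_{\R^N\times\R^N}(u(x)-u(z))(v(x)-v(z))K(x-z)\,dx\,dz .
\]
Solutions are weak solutions in $\cH_0^s(\O)$. Integrals without a domain or a measure are taken over $\R^N$.

A function is \emph{symmetric} if it depends only on $r=(r_1,\dots,r_k)$, and we then regard it also as a function on $[0,\infty)^k$. In these variables Lebesgue measure is a product measure. Let $\cX$ be the subspace of symmetric functions in $\cH_0^s(\O)$. For a bounded symmetric $V$, we write
\[
L_V:=(-\Delta)^s-V,\qquad \mu_1(V)<\mu_2(V)\leq\cdots\quad\text{for the eigenvalues of $L_V$ in }\cX .
\]
The eigenvalues are continuous in $V\in L^\infty$, and the first eigenfunction is positive in $\O$.

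We order a product of intervals coordinatewise, and denote by $Z\vee Z'$ and $Z\wedge Z'$ the coordinatewise maximum and minimum. \emph{Decreasing} means nonincreasing in every variable. A function $h$ is \emph{supermodular} if
\[
h(Z\wedge Z')+h(Z\vee Z')\geq h(Z)+h(Z')\qquad\text{for all }Z,Z' .
\]
By telescoping, it suffices to check this in each pair of variables. For nonnegative $F$ and $G$ we write
\[
F\preceq G\qquad\text{if}\qquad F(Z\wedge Z')\,G(Z\vee Z')\geq F(Z)\,G(Z')\quad\text{for all }Z,Z',
\]
and $F$ is \emph{log-supermodular} if $F\preceq F$. Nonnegative functions of one variable are log-supermodular, and so are products and positive powers of log-supermodular functions. If $F\preceq G$, then $hF\preceq G$ for every decreasing $h\geq0$; if moreover $G>0$, then $F/G$ is decreasing.

We use two classes of bounded, continuous, symmetric functions on $\R^N$:
\[
\cC:=\{\text{decreasing and supermodular}\},\qquad \cP:=\{\text{decreasing and log-supermodular}\}.
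\]
The class $\cC$ is a convex cone containing the constants. Furthermore,
\begin{align}\label{classes}
0\leq v\in\cC,\ \beta\geq1\ \Longrightarrow\ v^\beta\in\cC,\qquad\qquad v\in\cP,\ \beta>0\ \Longrightarrow\ v^\beta\in\cC .
\end{align}
Indeed, let $a\geq b,c\geq d\geq0$. If $a+d\geq b+c$, then $a^\beta+d^\beta\geq b^\beta+c^\beta$ for $\beta\geq1$, by convexity. If $ad\geq bc$, then $a(a+d-b-c)\geq(a-b)(a-c)\geq0$, and we apply this to the values of $v^\beta$.

Finally, we set
\[
S(a,b):=p\int_0^1(ta+(1-t)b)^{p-1}\,dt,\qquad\text{so that}\quad a^p-b^p=S(a,b)(a-b)\quad\text{for }a,b\geq0 .
\]

\subsection{Regularity results}

By Moser iteration and interior estimates, solutions of \eqref{main} and eigenfunctions of their linearized operators are bounded, and they are smooth in $\O$. Since $\O$ has edges, we record what is needed at the boundary.

\begin{lemma}\label{lem:reg}
Let $h\in\cH_0^s(\O)$ solve $(-\Delta)^sh=g$ in $\O$, with $g\in L^\infty(\O)$. Then $\|h\|_{C^s(\R^N)}\leq C\|g\|_{L^\infty(\O)}$, and $h/\delta^s$ extends continuously from $\O$ to the faces. Moreover, for every $v\in H^s(\R^N)\cap C_c(\R^N)$,
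\begin{align}\label{green}
\cE(h,v)=\int_\O gv-\int_{\R^N\setminus\O}v\,\cN h,\qquad\text{where }\cN h(x):=\int_\O K(x-z)h(z)\,dz .
\end{align}
\end{lemma}

\begin{proof}
As $\O$ is convex, the H\"older estimate is \cite[Proposition 1.1]{RS1}. Given a point of a face, choose a smooth domain $\O'\subset\O$ that agrees with $\O$ in a ball around this point, and a smooth cutoff $\zeta$ supported in that ball. Since $h\in C^s(\R^N)$ and $1+s>2s$, the product rule shows that $(-\Delta)^s(\zeta h)$ is bounded in $\O'$. The continuity of $h/\delta^s$ follows from \cite[Theorem 1.2]{RS1} in $\O'$.

The H\"older estimate gives $|\cN h|\leq C\delta^{-s}$ outside $\O$, so by mollification it suffices to prove \eqref{green} for $v\in C_c^\infty(\R^N)$. Let $0\leq\zeta_\eps\leq1$ be equal to $1$ near $\partial\O$ and supported in $\{\delta\leq\eps\}$, with $|\nabla\zeta_\eps|\leq C/\eps$. Then \eqref{green} holds for $(1-\zeta_\eps)v$, while
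\[
|\cE(h,\zeta_\eps v)|\leq C\,|\{\delta\leq\eps\}|\int\frac{|z|^s\min\{1,|z|/\eps\}}{|z|^{N+2s}}\,dz\leq C\eps^{1-s}\to0 .\qedhere
\]
\end{proof}

\subsection{Symmetry, supermodularity and compactness}

Let $e$ be a unit vector in one of the factors $\R^{n_i}$ and let $a\geq0$. Set $H:=\{x\cdot e>a\}$ and $O:=\O\cap H$, and let $\sigma$ be the reflection across $\partial H$. For a function $v$ on $H$, the fractional Laplacian of its $\sigma$-odd extension is given in $H$ by
\[
\cA_1v(x)=p.v.\int_H(v(x)-v(z))K_1(x,z)\,dz+m_1(x)v(x),\qquad K_1(x,z):=K(x-z)-K(x-\sigma z)>0,
\]
with $m_1\geq0$. Suppose that $v\in L^1(H)$ is nonnegative, that it is smooth and positive in $O$, and that $\cA_1v=qv$ in $O$. For a Lipschitz function $\varphi$ with compact support in $O$, testing with $\varphi^2/v$ gives the ground state representation (cf.\ \cite{FS})
\begin{align}\label{picone}
\int_H\varphi\,\cA_1\varphi-\int_Hq\varphi^2=\frac12\iint_{H\times H}K_1(x,z)v(x)v(z)\Big(\frac\varphi v(x)-\frac\varphi v(z)\Big)^2dx\,dz\geq0,
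\end{align}
where $\varphi/v:=0$ outside $O$.

Parts (i) and (ii) of the next lemma are of a known type, see \cite{JW,DIS2,FW1}. Part (iii) uses functions that are odd in two directions, as in \cite{DJ}.

\begin{lemma}\label{lem:sym}
Let $u$ be a solution of \eqref{main}.
\begin{itemize}
\item[(i)] $u$ is symmetric, $u\in W^{1,1}(\R^N)$, and $\partial_{r_i}u<0$ in $\O\cap\{r_i>0\}$ for every $i$.
\item[(ii)] Every Dirichlet eigenfunction of $(-\Delta)^s+\lambda-pu^{p-1}$ with eigenvalue $\mu\leq0$ is symmetric.
\item[(iii)] $u\in\cC$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By the moving plane theorem \cite[Theorem 1.1]{JW}, applied to every direction $e$ as above, $u$ is symmetric and decreasing. On each line parallel to a coordinate axis, $u$ is continuous, piecewise monotone, and smooth except at two points at most. Hence $u\in W^{1,1}(\R^N)$. Take $a=0$. The function $v:=-\partial_eu$ is odd and nonnegative in $H$, and $\cA_1v=qv$ in $O$ with $q:=pu^{p-1}-\lambda$. At a zero of $v$ in $O$ we would have $\cA_1v<0=qv$, so $v>0$ in $O$.

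(ii) Otherwise, after antisymmetrization, there are a direction $e$ and an eigenfunction $w$ with eigenvalue $\mu$ which is odd with respect to $\{x\cdot e=0\}$ and positive somewhere in $O$. We keep $v$ and $q$ as in (i). For $\eps>0$, the function $\varphi:=(w-\eps)_+1_H$ is Lipschitz with compact support in $O$. Since $K_1,m_1\geq0$,
\[
\int_H\varphi\,\cA_1\varphi\leq\int_H\varphi\,\cA_1w=\int_H(q+\mu)w\varphi\leq\int_Hq\varphi^2+\eps\int_Hq\varphi .
\]
Letting $\eps\to0$ in \eqref{picone} and using Fatou's lemma, we find that $w_+$ is a positive multiple of $v$ in $O$. So $\partial_eu$ is bounded. This contradicts the Hopf lemma \cite{FJ}, which gives $u((R_i-t)e)\geq ct^s$ for small $t>0$.

(iii) Let $e$ and $e'$ be unit vectors in two different factors and let $a,a'>0$. Let $H,\sigma$ and $H',\sigma'$ be the corresponding half-spaces and reflections, and set $Q:=H\cap H'$. By (i), $v:=u\circ\sigma-u$ is nonnegative in $H$ and positive in $O$. It solves $\cA_1v=qv$ in $O$, now with $q:=S(u,u\circ\sigma)-\lambda$. Supermodularity in each pair of variables follows if we show that
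\[
D:=v-v\circ\sigma'\leq0\quad\text{in }Q .
\]
If $x\in Q\setminus\O$, then $\sigma x$ or $\sigma'x$ lies outside $\O$, because $\O$ is a product. In the first case $v(x)=0$. In the second, $D(x)=u(\sigma x)-u(\sigma\sigma'x)$. In both cases $D(x)\leq0$. In $\O\cap Q$ we have $q\circ\sigma'\geq q$, and therefore
\[
(-\Delta)^sD=qv-(qv)\circ\sigma'\leq qD .
\]
On functions that are odd under both $\sigma$ and $\sigma'$, such as $D$, the fractional Laplacian acts in $Q$ as an operator $\cA_2$ of the same form as $\cA_1$. Its kernel and zero order coefficient are
\[
K_2(x,z):=K_1(x,z)-K_1(x,\sigma'z),\qquad m_2(x):=2\int_Q\big(K(x-\sigma z)+K(x-\sigma'z)\big)\,dz .
\]
We have $K_2>0$ in $Q\times Q$, because $K$ is a mixture of Gaussians, and for a Gaussian the double difference factors into positive terms. The function $\varphi:=(D-\eps)_+1_Q$ is Lipschitz with compact support in $\O\cap Q$, and
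\[
\int_H\varphi\,\cA_1\varphi+\iint_{Q\times Q}K_1(x,\sigma'z)\varphi(x)\varphi(z)\,dx\,dz=\int_Q\varphi\,\cA_2\varphi\leq\int_Q\varphi\,\cA_2D\leq\int_Qq\varphi^2+\eps\int_Qq\varphi .
\]
By \eqref{picone}, the double integral is $O(\eps)$. Since $K_1>0$, letting $\eps\to0$ gives $D_+=0$ in $Q$.
\end{proof}

Testing with $u$ shows that $\mu_1(pu^{p-1}-\lambda)<0$. By part (ii), a solution $u$ is therefore nondegenerate with Morse index one if and only if $\mu_2(pu^{p-1}-\lambda)>0$.

\begin{lemma}\label{lem:comp}
The solutions of \eqref{main} with $\lambda$ in a bounded set are bounded in $C^s(\R^N)$. Those with $\lambda$ in a compact subset of $(-\lambda_1^s(\O),\infty)$ form a compact subset of $\cX\cap C(\overline\O)$.
\end{lemma}

\begin{proof}
Suppose that $M_n:=\|u_n\|_{L^\infty}=u_n(0)\to\infty$. By interior estimates, a subsequence of $M_n^{-1}u_n(M_n^{-(p-1)/(2s)}x)$ converges locally uniformly to a bounded positive solution of $(-\Delta)^sv=v^p$ in $\R^N$. No such solution exists for subcritical $p$, see \cite{CLL}. The first claim now follows from Lemma~\ref{lem:reg}. The second follows from the first and the equation, since testing with $u$ gives $\|u\|_{L^\infty}^{p-1}\geq\lambda+\lambda_1^s(\O)$.
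\end{proof}

\subsection{Correlation inequalities}

We use the four functions theorem in the following form \cite[Theorem 2.1]{KR}.

\begin{theorem}\label{thm:four}
Let $m$ be a $\sigma$-finite product measure on a product of intervals, and let $f_1,\dots,f_4$ be nonnegative Borel functions with $f_1(Z)f_2(Z')\leq f_3(Z\wedge Z')f_4(Z\vee Z')$ for all $Z,Z'$. Then $\int f_1\,dm\int f_2\,dm\leq\int f_3\,dm\int f_4\,dm$.
\end{theorem}

It has two standard consequences. First, if $T$ is an integral operator whose kernel $T(Z,Y)$ is log-supermodular in all its variables, then
\begin{align}\label{holley}
F\preceq G\quad\Longrightarrow\quad TF\preceq TG .
\end{align}
To see this, take $T(Z,\cdot)F$, $T(Z',\cdot)G$, $T(Z\wedge Z',\cdot)F$ and $T(Z\vee Z',\cdot)G$ as the four functions. Second, let $\omega\in L^1(m)$ be log-supermodular, and let $a$ and $f$ be decreasing, with $a$ bounded and $f\omega\in L^1(m)$. Then we have the FKG inequality
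\begin{align}\label{fkg}
\int\omega\,dm\int af\omega\,dm\geq\int a\omega\,dm\int f\omega\,dm .
\end{align}
For $a,f\geq0$ take $a\omega$, $f\omega$, $af\omega$ and $\omega$. The general case follows by truncating and adding constants.

\section{The linear problem}\label{sec:linear}

\subsection{A heat flow in the extension}

Let $d\rho:=\kappa_sy^{1-2s}\,dx\,dy$ on $\R^N\times(0,\infty)$, where $\kappa_s:=2^{2s-1}\Gamma(s)/\Gamma(1-s)$. Let $\bL$ be the space of functions in $L^2(\rho)$ that are symmetric in $x$, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$, and let $\bH:=\{F\in\bL:|\nabla F|\in L^2(\rho)\}$. We regard their elements as functions of $Z=(r,y)$; in these variables $\rho$ is a product measure. The trace $\gamma:\bH\to H^s(\R^N)$ is continuous, and one-dimensional estimates in $y$ give
\begin{align}\label{trace}
\|F(\cdot,y)-\gamma F\|_{L^2}\leq Cy^s\|\nabla F\|,\qquad\|\gamma F\|_{L^2}^2\leq\eps\|\nabla F\|^2+C_\eps\|F\|^2\quad\text{for all }\eps>0 .
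\end{align}
Let $\eta_\eps(y)$ be the multiple of $1_{(0,\eps)}$ with $\int_0^\infty\eta_\eps\kappa_sy^{1-2s}\,dy=1$. By \eqref{trace}, for every bounded $g=g(x)$,
\begin{align}\label{eta}
\int\eta_\eps\,g\,FG\,d\rho\to\int g\,\gamma F\,\gamma G\quad\text{as }\eps\to0,\quad\text{uniformly for $F,G$ bounded in }\bH .
\end{align}

For $\varphi\in\cX$ let $P\varphi$ be its extension \cite{CS}. It is given by a positive Poisson kernel, $\gamma P\varphi=\varphi$, and $\int\nabla P\varphi\cdot\nabla F\,d\rho=\cE(\varphi,\gamma F)$ for all $F\in\bH$. By Plancherel's theorem and scaling, $\|P\varphi\|^2=C\int|\xi|^{2s-2}|\widehat\varphi|^2\,d\xi$. Since $\O$ is bounded and $N\geq2$, this is at most $C\|\varphi\|_{L^2}^2$. Thus $P:\cX\to\bH$ is bounded.

For a bounded symmetric $V$, let $A_V$ be the self-adjoint operator in $\bL$ given by the form
\[
\fa_V(F,G):=\int\nabla F\cdot\nabla G\,d\rho-\int V\,\gamma F\,\gamma G\qquad\text{on }\{F\in\bH:\gamma F\in\cX\}.
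\]
This form is closed and bounded below by \eqref{trace}. With $\varphi=\gamma F$ we have
\[
\fa_V(F,F)=\|\nabla(F-P\varphi)\|^2+\cE(\varphi,\varphi)-\int V\varphi^2 .
\]
Hence $\ker A_V=P(\ker L_V)$, and the negative spectral subspaces of $A_V$ and of $L_V$ in $\cX$ have the same dimension. Moreover, if $\varphi\in\cX$ and $L_V\varphi=g\in L^2(\O)$, then for $F\in\bL$ and $t>0$,
\begin{align}\label{ddt}
\frac d{dt}\langle P\varphi,e^{-tA_V}F\rangle=-\fa_V(P\varphi,e^{-tA_V}F)=-\int_\O g\,\gamma(e^{-tA_V}F).
\end{align}

The eigenfunctions of $A_V$ and the functions $e^{-tA_V}F$, $t>0$, are smooth in $\{y>0\}$, and we always use the smooth representatives. If $0\leq F\not\equiv0$, then $e^{-tA_V}F>0$ by the strong maximum principle.

The following observation is used whenever we pass to a limit. The maps $\vee$ and $\wedge$ pull null sets back to null sets. So the relation $F\preceq G$, if required only for almost every $(Z,Z')$, is stable under convergence in $\bL$, and for continuous functions it then holds everywhere. The same is true of monotonicity.

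\begin{lemma}\label{lem:flow}
Let $V,V_1,V_2\in\cC$, with $V_1-V_2$ nonnegative and decreasing. Let $t>0$, and let $F,G,\Phi\in\bL$ be nonnegative Borel functions.
\begin{itemize}
\item[(i)] If $F\preceq G$, then $e^{-tA_{V_1}}F\preceq e^{-tA_{V_2}}G$.
\item[(ii)] If $F$ is decreasing in $r$, then so is $e^{-tA_V}F$.
\item[(iii)] If $\Phi\neq0$ is log-supermodular, $f$ is decreasing and $f\Phi\in\bL$, then $e^{-tA_V}(f\Phi)/e^{-tA_V}\Phi$ is decreasing.
\end{itemize}
\end{lemma}

\begin{proof}
{\sl Step 1. The free flow.} Let $A$ be the operator of the form $\|\nabla F\|^2$ on all of $\bH$. The kernel of $e^{-tA}$ with respect to $\rho$ is the product of $k+1$ heat kernels of Bessel operators with Neumann conditions, of dimensions $n_1,\dots,n_k$ and $2-2s$. In dimension $d>0$, this kernel is a positive constant times
\[
e^{-(\alpha^2+\beta^2)/4t}\sum_{j\geq0}\frac1{j!\,\Gamma(j+d/2)}\Big(\frac{\alpha\beta}{4t}\Big)^{2j}.
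\]
The logarithm of the series is a convex function of $\log\alpha+\log\beta$, so the kernel is log-supermodular in $(\alpha,\beta)$. By \eqref{holley}, $e^{-tA}$ preserves the relation $\preceq$. It also preserves the nonnegative functions that decrease in $r$, because convolution with a Gaussian preserves radially decreasing functions.

{\sl Step 2. The potentials.} For $\eps,M>0$ and $j=1,2$, let
\[
g_j:=V_j-M1_{\R^N\setminus\O},\qquad\mathcal V_j(r,y):=\eta_\eps(y)\,g_j(r).
\]
Since $\O$ is a product, $1_\O$ is decreasing and supermodular, and hence so is $g_j$. If $Z=(r,y)$ and $Z'=(r',y')$ with $y\leq y'$, then $\mathcal V_j(Z\wedge Z')+\mathcal V_j(Z\vee Z')-\mathcal V_j(Z)-\mathcal V_j(Z')$ equals
\[
\eta_\eps(y')\big[g_j(r\wedge r')+g_j(r\vee r')-g_j(r)-g_j(r')\big]+\big[\eta_\eps(y)-\eta_\eps(y')\big]\big[g_j(r\wedge r')-g_j(r)\big]\geq0 .
\]
So $\mathcal V_j$ is supermodular. As $\mathcal V_1-\mathcal V_2$ is decreasing, $e^{t\mathcal V_1}\preceq e^{t\mathcal V_2}$. Therefore $F\preceq G$ implies $e^{t\mathcal V_1}F\preceq e^{t\mathcal V_2}G$. Note also that $e^{t\mathcal V_j}$ is decreasing in $r$.

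{\sl Step 3. Conclusion.} We have, strongly in $\bL$,
\[
e^{-tA_{V_j}}=\lim_{M\to\infty}\ \lim_{\eps\to0}\ \lim_{n\to\infty}\big(e^{-tA/n}e^{t\mathcal V_j/n}\big)^n .
\]
The limit in $n$ is Trotter's formula. As $\eps\to0$, the forms of $A-\mathcal V_j$ are uniformly bounded below and converge in norm on $\bH$, by \eqref{trace} and \eqref{eta}. The limit in $M$ is the monotone convergence theorem for closed forms \cite{Simon}. This proves (i) and (ii).

If $f$ is bounded and nonnegative, then $f\Phi\preceq\Phi$, so (iii) follows from (i) with $V_1=V_2=V$. For general $f$ we truncate and add constants.
\end{proof}

On the boundary $\{y=0\}$, the FKG inequality takes the following form.

\begin{lemma}\label{lem:fkg}
Let $\Phi,F\in\bH$ be continuous in $\{y>0\}$, with $\Phi$ positive and log-supermodular and $F/\Phi$ decreasing. Let $u\in\cP\cap\cX$, and let $a=a(r)$ be bounded and decreasing. Then
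\[
\int u\,\gamma\Phi\int a\,u\,\gamma F\geq\int a\,u\,\gamma\Phi\int u\,\gamma F .
\]
\end{lemma}

\begin{proof}
Apply \eqref{fkg} in the variable $r$, with $\omega=u\,\Phi(\cdot,y)$ and $f=(F/\Phi)(\cdot,y)$. Then let $y\to0$, using \eqref{trace}.
\end{proof}

\subsection{The first two eigenfunctions}

Suppose that $\mu_1(V)<0\leq\mu_2(V)$. Then $A_V$ has exactly one negative eigenvalue, which is simple. We denote by $\Psi_V$ its positive eigenfunction of norm one. We have $0\leq\gamma\Psi_V\not\equiv0$, since $\fa_V(\Psi_V,\Psi_V)<0$. For a bounded decreasing function $h=h(r,y)$, set
\[
F_{V,h}:=\big(h-\langle h\Psi_V,\Psi_V\rangle\big)\Psi_V .
\]
This function is orthogonal to $\Psi_V$. So, as $t\to\infty$, $e^{-tA_V}F_{V,h}$ converges in $\bL$ to the orthogonal projection of $F_{V,h}$ onto $\ker A_V$. We also note that
\begin{align}\label{total}
G\in\ker A_V,\quad\langle G,F_{V,h}\rangle=0\ \text{ for all }h\qquad\Longrightarrow\qquad G=0 .
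\end{align}
Indeed, $G\perp\Psi_V$, so the integral of $G\Psi_V$ vanishes over every set $\{Z\leq Z_0\}$.

\begin{theorem}\label{thm:second}
Let $V\in\cC$.
\begin{itemize}
\item[(i)] The positive first eigenfunction $\varphi$ of $L_V$ belongs to $\cP$, and $P\varphi$ is log-supermodular.
\item[(ii)] If $\mu_1(V)<0\leq\mu_2(V)$, then $\Psi_V$ is log-supermodular, and $e^{-tA_V}F_{V,h}/\Psi_V$ is decreasing for all $t>0$ and all bounded decreasing $h$.
\item[(iii)] If $\mu_2(V)=0$, there is $w\in\cX\setminus\{0\}$ such that $L_Vw=0$ and $Pw/\Psi_V$ is decreasing.
\end{itemize}
\end{theorem}

\begin{proof}
The Gaussian $G_0:=e^{-|Z|^2}$ is decreasing and log-supermodular. For (i), add a constant to $V$ so that $\mu_1(V)=0$. Then $e^{-tA_V}G_0$ converges to a positive multiple of $P\varphi$. By Lemma~\ref{lem:flow}, $P\varphi$ is log-supermodular and decreasing in $r$. Since $\varphi$ is continuous, $P\varphi(\cdot,y)\to\varphi$ pointwise as $y\to0$, and so $\varphi\in\cP$.

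In (ii), $e^{-tA_V}G_0$ converges to $\Psi_V$ after normalization, so $\Psi_V$ is log-supermodular. The second claim is Lemma~\ref{lem:flow}(iii) with $\Phi=\Psi_V$.

In (iii), $\ker A_V\neq\{0\}$. By \eqref{total}, there is an $h$ for which $e^{-tA_V}F_{V,h}$ has a nonzero limit $Pw\in\ker A_V$. By (ii), $Pw/\Psi_V$ is decreasing.
\end{proof}

The next lemma plays the role of the statement that $w$ changes sign only once. Let $\mathcal R:=\prod_i(0,R_i)$.

\begin{lemma}\label{lem:strict}
Let $V$ and $w$ be as in Theorem~\ref{thm:second}(iii), and let $u\in\cP\cap\cX$ be positive in $\O$. Let $a=a(r)$ be bounded, nonnegative and decreasing, and of class $C^1$ in $\mathcal R$ with $\partial_{r_i}a<0$ there for all $i$. If $\int auw=0$, then $\int uw<0$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:fkg}, with $\Phi=\Psi_V$ and $F=Pw$, gives $\int uw\leq0$. Suppose that $\int uw=0$, and let $\zeta\in C_c^\infty(\mathcal R)$. For small $\eps>0$ both functions $a\pm\eps\zeta$ are decreasing, and the same lemma gives $\pm\int\zeta uw\geq0$. Since $\zeta$ is arbitrary, $w=0$, a contradiction.
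\end{proof}

\section{The nondegenerate branch}\label{sec:branch}

In this section we prove Theorem~\ref{thm:branch}. We start with two Pohozaev identities. In smooth domains they follow from the work of Ros-Oton and Serra \cite{RS2}; we give a direct proof that allows for edges. For a solution $u$ of \eqref{main} and $h$ as in Lemma~\ref{lem:reg}, let
\[
B(h):=\sum_{i=1}^kR_i\int_{\Gamma_i}\frac u{\delta^s}\,\frac h{\delta^s}\,d\sigma .
\]

\begin{lemma}\label{lem:poho}
Let $u$ solve \eqref{main} and let $w$ solve \eqref{lin}. Then $\int u^pw=0$ and, for a constant $C_*=C_*(N,s)>0$,
\[
C_*B(u)=\Big(2s-\frac{N(p-1)}{p+1}\Big)\int u^{p+1}-2s\lambda\int u^2,\qquad C_*B(w)=-2s\lambda\int uw .
\]
\end{lemma}

\begin{proof}
Testing \eqref{main} with $w$ and \eqref{lin} with $u$ gives $\int u^pw=0$. Let $h\in\{u,w\}$ and $g:=(-\Delta)^sh|_\O$. For $\kappa>1$, the function $u_\kappa:=u(\cdot/\kappa)$ solves $(-\Delta)^su_\kappa=\kappa^{-2s}(u_\kappa^p-\lambda u_\kappa)$ in $\kappa\O\supset\O$. By \eqref{green},
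\begin{align}\label{dil}
\int_{\kappa\O\setminus\O}u_\kappa\,\cN h=\int_\O\big[g\,u_\kappa-\kappa^{-2s}(u_\kappa^p-\lambda u_\kappa)h\big].
\end{align}
Both sides vanish at $\kappa=1$. We divide by $\kappa-1$ and let $\kappa\to1^+$. Since $u\in W^{1,1}(\R^N)\cap L^\infty(\R^N)$, the right side tends to
\[
2s\int_\O(u^p-\lambda u)h+\int_\O\big[(pu^{p-1}-\lambda)h-g\big]\,x\cdot\nabla u .
\]
The bracket is $0$ for $h=w$ and $(p-1)u^p$ for $h=u$. After an integration by parts, these are the right sides in the statement.

For the left side, let $x\notin\overline\O$ tend to a point $\xi\in\Gamma_i$ with outer normal $\nu$. We have
\[
\delta(x)^s\,\cN h(x)=\int_{|z|\geq1}\delta(x)^{-s}h(x+\delta(x)z)K(z)\,dz\ \to\ C_0\,\frac h{\delta^s}(\xi),\qquad C_0:=\int(-z\cdot\nu-1)_+^sK(z)\,dz,
\]
by Lemma~\ref{lem:reg}, since the integrand is bounded by $C|z|^{-N-s}$. Now write the points of $\kappa\O\setminus\O$ as $x=(1+(\kappa-1)t)\xi$, with $\xi\in\partial\O$ and $t\in(0,1)$. Over $\Gamma_i$ we have $dx=(\kappa-1)(1+(\kappa-1)t)^{N-1}R_i\,d\sigma\,dt$. For fixed $\xi\in\Gamma_i$ and $t$,
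\[
u_\kappa(x)\,\cN h(x)\to C_0\Big(\frac{1-t}t\Big)^s\frac u{\delta^s}(\xi)\,\frac h{\delta^s}(\xi).
\]
Moreover $|u_\kappa\,\cN h|\leq Ct^{-s}$, because $u_\kappa(x)\leq C(\kappa-1)^s$ and $\delta(x)\geq(\kappa-1)tR_i$. By dominated convergence, the left side of \eqref{dil}, divided by $\kappa-1$, tends to $C_*B(h)$ with $C_*:=C_0\int_0^1(1-t)^st^{-s}\,dt$.
\end{proof}

The main step is the following.

\begin{theorem}\label{thm:nondeg}
If $u\in\cP$ is a solution of \eqref{main}, then $\mu_2(pu^{p-1}-\lambda)\neq0$.
\end{theorem}

\begin{proof}
Let $V_0:=u^{p-1}-\lambda$ and $V:=pu^{p-1}-\lambda$. Both belong to $\cC$ by \eqref{classes}, and $\mu_1(V_0)=0$. Suppose that $\mu_2(V)=0$. Take $w$ from Theorem~\ref{thm:second}(iii), and set $U:=Pu$ and $\Psi:=\Psi_V$. The functions $\Psi$ and $U$ are log-supermodular, and they are normalized limits of $e^{-tA_V}G_0$ and $e^{-tA_{V_0}}G_0$. Since $V-V_0$ is nonnegative and decreasing, Lemma~\ref{lem:flow}(i) gives $\Psi\preceq U$. Since $\int u^pw=0$, Lemma~\ref{lem:strict} with $a=u^{p-1}$ gives
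\[
\beta:=\frac{\int uw}{\int u^2}<0 .
\]

{\sl Step 1. If $a=a(r)$ is bounded and decreasing and $\int au^2=0$, then $\int auw\geq0$.}

For $\eps>0$ let
\[
\Phi:=\eta_\eps u^{p-1}\Psi,\qquad F:=\eta_\eps u^{p-1}(Pw-c_\eps\Psi),
\]
where $c_\eps$ is chosen so that $\langle F,U\rangle=0$. By \eqref{eta}, $c_\eps\to\int u^pw\big/\int u^p\,\gamma\Psi=0$. The function $\Phi$ is log-supermodular, $\Phi\preceq U$, and $F=f\Phi$ with $f:=Pw/\Psi-c_\eps$ decreasing. Let $\Phi_t:=e^{-tA_{V_0}}\Phi$ and $F_t:=e^{-tA_{V_0}}F$. By Lemma~\ref{lem:flow}, $\Phi_t$ is log-supermodular, and both $\Phi_t/U$ and $F_t/\Phi_t$ are decreasing. In particular, $\gamma\Phi_t\geq u\,(\Phi_t/U)(\cdot,1)>0$ in $\O$. Since $A_{V_0}\geq0$ and its kernel is spanned by $U$, we have $\langle F_t,U\rangle=0$, and $F_t\to0$ in $\bL$ as $t\to\infty$.

We now use the FKG inequality three times. First, Lemma~\ref{lem:fkg} for the quotient $\Phi_t/U$ gives $\int au\,\gamma\Phi_t\geq0$. Second, \eqref{fkg} for the measure $U\Phi_t\,d\rho$ and the decreasing functions $\eta_{\eps'}$ and $F_t/\Phi_t$ gives $\int\eta_{\eps'}UF_t\,d\rho\geq0$. Letting $\eps'\to0$, we get $\int u\,\gamma F_t\geq0$. Third, Lemma~\ref{lem:fkg} for the quotient $F_t/\Phi_t$ gives
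\[
\int au\,\gamma F_t\geq\frac{\int au\,\gamma\Phi_t\int u\,\gamma F_t}{\int u\,\gamma\Phi_t}\geq0 .
\]
Since $\int au^2=0$, there is $\varphi\in\cX$ with $L_{V_0}\varphi=au$. By \eqref{ddt}, $\langle P\varphi,F_t\rangle$ is nonincreasing in $t$. It tends to $0$, so $\langle P\varphi,F\rangle\geq0$. Letting $\eps\to0$, we obtain $\int u^{p-1}w\varphi\geq0$. Finally, $L_{V_0}w=(p-1)u^{p-1}w$, and therefore
\[
\int auw=(p-1)\int u^{p-1}w\varphi\geq0 .
\]

{\sl Step 2. An averaged Hopf lemma.}

Let $E:=\O\cap\{r_i>R_i-\eps\}$. Step 1, applied to a constant minus $1_{\{r_i>R_i-\eps\}}$, gives $\int_Euw\leq\beta\int_Eu^2$. We divide by $\eps^{1+2s}$ and let $\eps\to0$. Since $u+|w|\leq C(R_i-r_i)^s$ in $\O$, Lemma~\ref{lem:reg} and dominated convergence yield
\[
\int_{\Gamma_i}\frac u{\delta^s}\,\frac w{\delta^s}\,d\sigma\leq\beta\int_{\Gamma_i}\Big(\frac u{\delta^s}\Big)^2d\sigma\qquad\text{for }i=1,\dots,k .
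\]

{\sl Step 3. Conclusion.}

By Step 2, Lemma~\ref{lem:poho} and the definition of $\beta$,
\[
0\leq C_*\big(\beta B(u)-B(w)\big)=\beta\Big(2s-\frac{N(p-1)}{p+1}\Big)\int u^{p+1}.
\]
The right side is negative, because $\beta<0$ and $p$ is subcritical. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:branch}}

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
Call a solution $u$ \emph{regular} if $u\in\cP$ and $\mu_2(pu^{p-1}-\lambda)>0$. We construct a curve of regular solutions.

{\sl Step 1. An iteration that preserves $\cP$.}

Let $\lambda>-\lambda_1^s(\O)$, $J_\lambda(v):=\cE(v,v)+\lambda\int v^2$, and $\Sigma:=\{v\in\cX:v\geq0,\ \|v\|_{L^{p+1}}=1\}$. For $v\in\Sigma$, let $T_\lambda v\in\Sigma$ be the minimizer of $J_\lambda(\varphi)/\int v^{p-1}\varphi^2$ over $\varphi\in\cX$. It exists because $\cX$ embeds compactly in $L^{p+1}$, and it is unique because minimizers do not change sign. For the same reasons, $(\lambda,v)\mapsto T_\lambda v$ is continuous from the topology of $\R\times L^{p+1}$ to that of $\cX$. The fixed points of $T_\lambda$ are the normalized solutions of \eqref{main}. By H\"older's inequality,
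\[
J_\lambda(T_\lambda v)\leq\frac{J_\lambda(T_\lambda v)}{\int v^{p-1}(T_\lambda v)^2}\leq J_\lambda(v),
\]
and the first inequality is strict unless $T_\lambda v=v$. Hence every orbit $(T_\lambda^nv)_n$ is precompact in $\cX$, and its limit points are fixed points.

If $v\in\cP$, then $T_\lambda v$ is the first eigenfunction for a potential $cv^{p-1}-\lambda\in\cC$, with $c>0$. So $T_\lambda v\in\cP$ by Theorem~\ref{thm:second}(i). The limit points of the orbit are continuous, and therefore they also belong to $\cP$.

{\sl Step 2. The beginning of the curve.}

Let $\varphi_1\in\Sigma$ be the first eigenfunction of $(-\Delta)^s$. It lies in $\cP$ by Theorem~\ref{thm:second}(i). Every solution satisfies $\int u^p\varphi_1=(\lambda+\lambda_1^s(\O))\int u\varphi_1$. By Lemma~\ref{lem:comp}, all solutions therefore tend to $0$ uniformly as $\lambda\to-\lambda_1^s(\O)$. So, for $\lambda$ close to $-\lambda_1^s(\O)$, any two solutions $u,v$ satisfy $\mu_2(S(u,v)-\lambda)>0$. If $u\neq v$, then $u-v$ is a first eigenfunction for this potential. It then has a strict sign, contrary to $\int uv(u^{p-1}-v^{p-1})=0$. Thus the solution is unique for these $\lambda$. It belongs to $\cP$ by Step 1, applied to the orbit of $\varphi_1$, and so it is regular.

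{\sl Step 3. Local continuation.}

Let $u_0$ be a regular solution for $\lambda=\lambda_0$. We apply the implicit function theorem to the $C^1$ map $(\lambda,u)\mapsto(-\Delta)^su+\lambda u-u_+^p$ from $\R\times\cX$ to the dual of $\cX$. The solutions near $(\lambda_0,u_0)$ form a $C^1$ curve $\lambda\mapsto u_\lambda$. By Lemma~\ref{lem:comp} it is continuous in $C(\overline\O)$, so $\mu_2$ stays positive near $\lambda_0$. It remains to see that $u_\lambda\in\cP$.

Let $v_0\in\Sigma$ be the normalization of $u_0$, and let $\Sigma_\eps$ be the closed ball in $\Sigma$ with centre $v_0$ and radius $\eps$ in the norm of $\cX$. The quadratic form of the linearized operator is nondegenerate of index one, and it is negative on $u_0$. Hence it is coercive on $\{\varphi\in\cX:\int u_0^p\varphi=0\}$, which is the orthogonal complement of $u_0$ for this form. By Taylor's formula, there is $c>0$ such that, for all small $\eps$,
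\[
J_{\lambda_0}(v)\geq J_{\lambda_0}(v_0)+c\|v-v_0\|_\cX^2\qquad\text{for }v\in\Sigma_\eps .
\]
Choose $\eps'\in(0,\eps)$ such that $T_\lambda(\Sigma_{\eps'})\subset\Sigma_\eps$ for $\lambda$ near $\lambda_0$. If $\lambda$ is close enough to $\lambda_0$, every $v\in\Sigma_\eps$ with $J_\lambda(v)\leq J_\lambda(v_0)$ lies in $\Sigma_{\eps'}$. The orbit $(T_\lambda^nv_0)_n$ then stays in $\Sigma_{\eps'}$, and Step 1 gives a normalized solution in $\cP\cap\Sigma_{\eps'}$. If $\eps$ is small, local uniqueness shows that it is a multiple of $u_\lambda$.

{\sl Step 4. Conclusion.}

By Steps 2 and 3, there is a maximal interval $(-\lambda_1^s(\O),\lambda^*)$ carrying a $C^1$ curve of regular solutions. Suppose that $\lambda^*<\infty$. By Lemma~\ref{lem:comp}, the curve accumulates at a solution $u^*\in\cP$ for $\lambda=\lambda^*$, with $\mu_2(p(u^*)^{p-1}-\lambda^*)\geq0$. By Theorem~\ref{thm:nondeg}, $u^*$ is regular. Step 3 gives a curve of regular solutions through $u^*$, which agrees with the previous one to the left of $\lambda^*$ by local uniqueness. This contradicts maximality.
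\end{proof}

\section{The uniqueness of the solution}\label{sec:uniq}

In this section $p\geq2$. By Lemma~\ref{lem:sym}(iii) and \eqref{classes}, every solution $u$ satisfies $u^{p-1}\in\cC$, and hence $u\in\cP$ by Theorem~\ref{thm:second}(i). In the same way, $S(u,v)\in\cC$ for any two solutions $u,v$, with equal or different values of $\lambda$.

\begin{lemma}\label{lem:pair}
Let $u$ and $v$ solve \eqref{main} with parameters $\lambda$ and $\lambda-\tau$ respectively, where $\tau\geq0$. Let $V:=S(u,v)-\lambda$ and $b:=S(u,v)-v^{p-1}$. Then $\mu_1(V)<0$. If $\tau>0$, the following also hold.
\begin{itemize}
\item[(i)] $\mu_2(V)\neq0$.
\item[(ii)] Suppose that $\mu_2(V)>0$ and that $\overline b:=\int bv\,\gamma\Psi_V\big/\int v\,\gamma\Psi_V$ is larger than $\tau$. Then, for every bounded decreasing $h$,
\[
\Big\langle P\Big(u-v-\frac\tau{\overline b-\tau}\,v\Big),F_{V,h}\Big\rangle\geq0 .
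\]
\end{itemize}
\end{lemma}

\begin{proof}
Since $S(u,v)>u^{p-1}$ in $\O$, testing with $u$ gives $\mu_1(V)<0$. The equations for $u$ and $v$ give
\begin{align}\label{two}
L_V(u-v)=-\tau v,\qquad L_Vv=(\tau-b)v .
\end{align}
Moreover,
\[
b=(p-1)\,u\int_0^1(tu+(1-t)v)^{p-2}\,dt .
\]
As $p\geq2$, the function $b$ is nonnegative and decreasing, with $\partial_{r_i}b<0$ in $\mathcal R$ for all $i$.

(i) Suppose that $\mu_2(V)=0$, and take $w$ from Theorem~\ref{thm:second}(iii). Testing \eqref{two} with $w$ gives $\int vw=0$ and $\int bvw=0$. This contradicts Lemma~\ref{lem:strict}.

(ii) Let $\theta:=\tau/(\overline b-\tau)>0$ and $\varphi:=u-v-\theta v$. By \eqref{two}, $L_V\varphi=\theta(b-\overline b)v$. Let $F_t:=e^{-tA_V}F_{V,h}$. Theorem~\ref{thm:second}(ii) and Lemma~\ref{lem:fkg} give $\int(b-\overline b)v\,\gamma F_t\geq0$. By \eqref{ddt}, $\langle P\varphi,F_t\rangle$ is nonincreasing in $t$. It tends to $0$, because $\ker A_V=\{0\}$. So it is nonnegative at $t=0$.
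\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniq}}

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
Let $(u_\lambda)$ be the curve of Theorem~\ref{thm:branch}, and let $u$ be any solution of \eqref{main} with $\lambda=\lambda_0$. It suffices to show that $u=u_{\lambda_0}$. Set
\[
V_\lambda:=S(u,u_\lambda)-\max\{\lambda,\lambda_0\}\qquad\text{for }\lambda>-\lambda_1^s(\O).
\]
This is the potential of Lemma~\ref{lem:pair} for the solutions $u$ and $u_\lambda$, ordered by their parameters, with $\tau=|\lambda-\lambda_0|$. It depends continuously on $\lambda$ in $L^\infty$.

{\sl Step 1. We show that $\mu_2(V_\lambda)>0$ for all $\lambda\neq\lambda_0$.}

By Lemma~\ref{lem:pair}(i) and continuity, it is enough to check this at the two ends of the curve. As $\lambda\to-\lambda_1^s(\O)$, we have $V_\lambda\to u^{p-1}-\lambda_0$ uniformly, and
\[
\mu_2(u^{p-1}-\lambda_0)>\mu_1(u^{p-1}-\lambda_0)=0 .
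\]
Next, $S(a,t)/t^{p-1}\to1$ as $t\to\infty$, uniformly for $0\leq a\leq\|u\|_{L^\infty}$. Hence $S(u,u_\lambda)\leq\frac{p+1}2u_\lambda^{p-1}+C$, with $C$ independent of $\lambda$. Since $u_\lambda$ has Morse index one, $J_\lambda(\varphi)\geq p\int u_\lambda^{p-1}\varphi^2$ on a subspace of $\cX$ of codimension one. On this subspace, for $\lambda>\lambda_0$,
\[
\cE(\varphi,\varphi)-\int V_\lambda\varphi^2\geq\frac{p-1}{2p}J_\lambda(\varphi)-C\int\varphi^2\geq\Big(\frac{p-1}{2p}\lambda-C\Big)\int\varphi^2 .
\]
So $\mu_2(V_\lambda)>0$ for large $\lambda$.

{\sl Step 2. Conclusion.}

Let $V:=V_{\lambda_0}$. By Lemma~\ref{lem:pair} and Step 1, $\mu_1(V)<0\leq\mu_2(V)$. By \eqref{two} with $\tau=0$, the function $G:=P(u_{\lambda_0}-u)$ lies in $\ker A_V$.

As $\lambda\to\lambda_0$, the forms $\fa_{V_\lambda}$ converge in norm to $\fa_V$, whose lowest eigenvalue is simple and isolated. Therefore $\Psi_{V_\lambda}\to\Psi_V$ in $\bH$, and $F_{V_\lambda,h}\to F_{V,h}$ in $\bL$ for every bounded decreasing $h$. It also follows that the number $\overline b$ in Lemma~\ref{lem:pair}(ii) has a positive limit from each side, while $\tau\to0$. Letting $\lambda\to\lambda_0^+$ in that lemma gives $\langle G,F_{V,h}\rangle\geq0$. For $\lambda<\lambda_0$ the roles of the two solutions are exchanged, and letting $\lambda\to\lambda_0^-$ gives $\langle G,F_{V,h}\rangle\leq0$. By \eqref{total}, $G=0$, that is, $u=u_{\lambda_0}$.
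\end{proof}

\begin{remark}[On the hypotheses]\label{rmk:limits}
The condition $p\geq2$ is used only in this section, to show that $u^{p-1}$ and $S(u,v)$ are supermodular and that $b$ is decreasing. For $1<p<2$, every solution is supermodular by Lemma~\ref{lem:sym}, but we do not know whether every solution is log-supermodular, nor whether uniqueness holds. The product structure enters through the supermodularity of $1_\O$. This property fails for every other domain that is symmetric and convex in the coordinate directions, so a different idea is needed there.
\end{remark}

\end{document}
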